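\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\BA}{{\mathbb A}}
\newcommand{\BC}{{\mathbb C}}
\newcommand{\BE}{{\mathbb E}}
\newcommand{\BF}{{\mathbb F}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\BQ}{{\mathbb Q}}
\newcommand{\BR}{{\mathbb R}}
\newcommand{\BZ}{{\mathbb Z}}
\newcommand{\CA}{{\mathcal A}}
\newcommand{\CE}{{\mathcal E}}
\newcommand{\CL}{{\mathcal L}}
\newcommand{\CS}{{\mathcal S}}
\newcommand{\CZ}{{\mathcal Z}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\ff}{{\mathfrak f}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fk}{{\mathfrak k}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\gl}{{\mathfrak{gl}}}
\newcommand{\GL}{{\mathrm{GL}}}
\newcommand{\SL}{{\mathrm{SL}}}
\newcommand{\PGL}{{\mathrm{PGL}}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
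\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title{Monomial Curves and Hecke Points on $\GL(d)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $e_1,\dots,e_d$ be distinct integers. We prove that the $p-1$ lattices
$\{x\in\BZ^d:\sum_i c_it^{e_i}x_i\equiv 0 \bmod p\}$, $t\in\BF_p^\times$, equidistribute in the space of lattices as the prime $p$ tends to infinity, uniformly in the coefficients $c_i\in\BF_p^\times$. The case $d=2$ is due to M. Einsiedler, M. Luethi and N. Shah \cite{ELS21}. The proof combines an entropy argument on the adelic quotient with an estimate that keeps these lattices away from all intermediate subgroups. It also applies to the lattices of generalized Reed--Solomon codes.
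\end{abstract}

\maketitle

\tableofcontents

\section{Introduction, Background and History}

Lattices defined by a linear congruence
\begin{equation}\label{eq:cong}
y_1x_1+y_2x_2+\cdots+y_dx_d\equiv 0 \pmod p
\end{equation}
have long served as a finite model for a random lattice. C. A. Rogers \cite{Ro47} averaged over lattices of prime index to prove the Minkowski--Hlawka theorem. In the language of automorphic forms, the solution lattices of \eqref{eq:cong} are the Hecke neighbours of $\BZ^d$ at $p$. When $y$ runs over the whole projective space $\BP^{d-1}(\BF_p)$, they equidistribute in $\SL_d(\BZ)\backslash\SL_d(\BR)$, by the work of L. Clozel, H. Oh and E. Ullmo \cite{COU01} and of D. Goldstein and A. Mayer \cite{GM03}. A. Str\"ombergsson and A. Venkatesh \cite{SV05} used this to find the statistics of small solutions of random congruences.

Often the vector $y$ is not free, but lies on a curve. For instance, the joint behaviour of the terms $u_{n+e_1},\dots,u_{n+e_d}$ of the pseudorandom sequence $u_{n+1}\equiv tu_n \pmod p$ is governed by \eqref{eq:cong} with $y=(t^{e_1},\dots,t^{e_d})$. The shortest vector of this lattice is what the spectral test of R. Coveyou and R. MacPherson \cite{CM67} measures, in the lacunary form used by P. L'Ecuyer and R. Couture \cite{LC97}. The question is then whether these $p-1$ lattices, among about $p^{d-1}$ Hecke neighbours, still equidistribute.

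For $d=2$ the answer is yes. This was proved, with a power saving and for all moduli, by M. Einsiedler, M. Luethi and N. Shah \cite{ELS21}, following the work \cite{EMSS16} on primitive rational points on horospheres. For $d=2$ and prime modulus, the family has positive density in the Hecke orbit. For $d\geq 3$ it has density about $p^{2-d}$. We know of no earlier equidistribution theorem, for prime moduli, for a curve such as $(1,t,t^3)$, whose only continuous symmetry is a torus.

The main result of this paper is that equidistribution holds in every dimension, for all distinct exponents, and uniformly for all translates of the curve by diagonal matrices (see Theorem \ref{thm:main}). We also treat the orbit of a maximum distance separable code under the full diagonal group (see Theorem \ref{thm:mds}).

Any limit of these families lifts to a measure on $\PGL_d(\BQ)\backslash\PGL_d(\BA)$ which is invariant under the matrices $\diag(b^{e_1},\dots,b^{e_d})$, $b\in\BQ^\times$. There are two difficulties in showing that it is uniform. First, the acting torus is far from maximal. Second, it may lie in a proper irreducible subgroup, such as an orthogonal or symplectic group, and the limit could charge the closed orbits of that subgroup. We deal with the second difficulty by an elementary argument. A lattice near such an orbit carries a rational Lie algebra of small height which contains $\diag(e_1,\dots,e_d)$ modulo many small primes. At some scale this property has to fail, and a random product of primes at that scale then increases the height. This forces such lattices to be rare.

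The paper is organized as follows. In Section 2 we state the main theorems. In Section 3 we reduce them to a criterion for adelic measures (Proposition \ref{prop:rigid}) and to the verification of its hypotheses. Section 4 collects the ergodic theory that we need, and Section 5 proves the criterion. In Section 6 we estimate the mass near intermediate subgroups (see Theorem \ref{thm:avoid}). The proof is completed in Section 7, and Section 8 contains applications.

Several ideas come from earlier work. M. Einsiedler and E. Lindenstrauss \cite{EL23} classified the measures on the adelic quotient of $\SL_2$ that are invariant under the rational diagonal group. In Section 5 we follow them in conditioning on the leafwise measures, and in playing recurrence against Diophantine separation, an idea which goes back to J. Bourgain and E. Lindenstrauss \cite{BL03}. The use of a first moment bound is as in the work of Einsiedler, Lindenstrauss, Michel and Venkatesh \cite{ELMV11} on cubic fields. The induction in Section 6 is in the spirit of the linearization and non-divergence arguments of \cite{DM93} and \cite{KM98} for unipotent flows. For products of two forms of $\GL_2$, related problems were treated with analytic number theory by I. Khayutin \cite{Kh19} and by V. Blomer and Ph. Michel \cite{BM23}.

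\section{Hecke points on torus orbits}

Fix $d\geq2$. Vectors are rows, and matrices act on the right. Let $\CL=\SL_d(\BZ)\backslash\SL_d(\BR)$ be the space of unimodular lattices in $\BR^d$, and let $m_\CL$ be its invariant probability measure. For a lattice $\Lambda\subset\BR^d$, we write $[\Lambda]\in\CL$ for its dilate of covolume one. For a subspace $C\subset\BF_p^d$ of codimension $k$, we put
\[
\Lambda(C):=\{x\in\BZ^d:\ x \bmod p\in C\},
\]
so that $[\Lambda(C)]=p^{-k/d}\Lambda(C)$.

Let $e_1,\dots,e_d$ be distinct integers. For $c\in(\BF_p^\times)^d$ and $t\in\BF_p^\times$, we define
\[
\Lambda_{c,t}:=\Big\{x\in\BZ^d:\ \sum_{i=1}^d c_it^{e_i}x_i\equiv0 \pmod p\Big\}.
\]
Our main result is the following.

\begin{thm}\label{thm:main}
For every bounded continuous function $f$ on $\CL$, we have
\[
\lim_{p\to\infty}\ \max_{c\in(\BF_p^\times)^d}\ \Big|\frac1{p-1}\sum_{t\in\BF_p^\times}f([\Lambda_{c,t}])-\int_\CL f\,dm_\CL\Big|=0,
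\]
where $p$ runs over the primes.
\end{thm}

A subspace $C\subset \BF_p^d$ of codimension $k$ is called \emph{maximum distance separable} (MDS) if each of its non-zero vectors has more than $k$ non-zero coordinates. Reed--Solomon codes are examples. The translates of a Reed--Solomon code by diagonal matrices are the generalized Reed--Solomon codes with the same evaluation points.

\begin{thm}\label{thm:mds}
Let $1\leq k\leq d-1$, and let $f$ be bounded and continuous on $\CL$. As $p\to\infty$, we have
\[
\frac1{(p-1)^d}\sum_{\tau\in(\BF_p^\times)^d}f\big([\Lambda(C\diag(\tau))]\big)\longrightarrow\int_\CL f\,dm_\CL,
\]
uniformly over the MDS subspaces $C\subset\BF_p^d$ of codimension $k$.
\end{thm}

\begin{rmk}
The exponents in Theorem \ref{thm:main} have to be distinct. If $e_1=e_2$ and $c_1=c_2$, every $\Lambda_{c,t}$ contains $(1,-1,0,\dots,0)$, and all the mass escapes. Our proof gives no rate of convergence.
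\end{rmk}

Throughout the paper we write
\[
a(b):=\diag(b^{e_1},\dots,b^{e_d}),\qquad Y:=\diag(e_1,\dots,e_d).
\]
The letters $p$ and $q$ denote primes. The \emph{height} of a rational matrix, or of a rational number, is the maximum of its least common denominator and the absolute values of the corresponding numerators. Implied constants may always depend on $d$, on the $e_i$, and on the constant $D$ in Definition \ref{def:adm}.

\section{Reduction of Proof}

\subsection{Reduction Step 1: A first moment bound}

We treat the two theorems together.

\begin{defn}\label{def:adm}
Fix $1\leq k\leq d-1$. For $p$ in an infinite set of primes, let $\BP_p$ be a probability measure on the subspaces $C\subset\BF_p^d$ of codimension $k$. We call this sequence \emph{admissible} if the following conditions hold.
\begin{itemize}
\item[(H1)] $\BP_p$ is invariant under $C\mapsto Ca(b)$ for all $b\in\BF_p^\times$.
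\item[(H2)] There is a constant $D$ with $\BP_p(x\in C)\leq Dp^{-k}$ for all $p$ and all non-zero $x\in\BF_p^d$.
\item[(H3)] Either $k=1$ and no $C$ in the support of $\BP_p$ contains a coordinate vector, or the differences $e_i-e_j$ $(i\neq j)$ are pairwise distinct.
\end{itemize}
\end{defn}

We also regard $\BP_p$ as the law of the random lattice $\Lambda=\Lambda(C)$, and we let $\nu_p$ be the law of $[\Lambda]$.

\begin{thm}\label{thm:adm}
For every admissible sequence, $\nu_p$ converges weakly to $m_\CL$.
\end{thm}

\begin{proof}[Theorem \ref{thm:adm} implies Theorems \ref{thm:main} and \ref{thm:mds}]
To get uniformity, it suffices to treat an arbitrary choice of $c$, or of $C$, for each $p$ in an infinite set.

In Theorem \ref{thm:main}, the matrix $a(b)$ replaces $t$ by $t/b$. Condition (H2) holds because a non-zero Laurent polynomial $\sum_i c_ix_it^{e_i}$ has at most $\max_{i,j}|e_i-e_j|$ roots in $\BF_p^\times$. The first alternative of (H3) holds because the $c_i$ are non-zero.

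In Theorem \ref{thm:mds}, we choose $e_i=2^i$, so that (H1) and (H3) hold. Let $x\neq 0$ have $w$ non-zero coordinates. Then $x\diag(\tau)^{-1}$ is uniform among the $(p-1)^w$ vectors with the same support. None of them lies in $C$ if $w\leq k$, and at most $p^{w-k}$ of them do if $w>k$. Hence (H2) holds with $D=2^d$.
\end{proof}

From now on we fix an admissible sequence.

\begin{lem}\label{lem:first}
The sequence $\nu_p$ is tight. If $\nu$ is a limit point and $E\subset\BR^d$ is a Lebesgue null set, then $\nu$-almost no lattice has a non-zero vector in $E$.
\end{lem}

\begin{proof}
Let $E'$ be a bounded open set whose boundary is null. For large $p$, no non-zero vector of $p\BZ^d$ lies in $p^{k/d}E'$. By (H2), the probability that $[\Lambda]$ has a non-zero vector in $E'$ is at most
\[
Dp^{-k}\,\#(\BZ^d\cap p^{k/d}E')=D\vol(E')+o(1).
\]
Taking small balls for $E'$, we get tightness from Mahler's criterion. The event in question is open in $\CL$, so its $\nu$-measure is at most $D\vol(E')$. Now cover $E$ by countably many balls of small total volume.
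\end{proof}

\subsection{Reduction Step 2: Passage to the adeles}

Let $G=\PGL_d$, $K_q=G(\BZ_q)$, $K=\prod_qK_q$ and $X=G(\BQ)\backslash G(\BA)$. Every point of $X$ has a representative $g\in G(\BR)\times K$, which is unique up to $G(\BZ)$. The map
\[
X\to\CL,\qquad G(\BQ)g\mapsto[\BZ^dg_\infty]\qquad(g\in G(\BR)\times K)
\]
is proper and $\SL_d(\BR)$-equivariant. The group $\BQ^\times$ acts on $X$ by $x\mapsto xa(b)$, where $a(b)$ is embedded diagonally in $G(\BA)$.

Let $\Lambda=\Lambda(C)$, and let $\beta$ be a basis matrix of $\Lambda$, that is, $\Lambda=\BZ^d\beta$. Then $\beta\in\GL_d(\BZ_q)$ for $q\neq p$. Let $\beta^{(p)}\in G(\BA)$ be equal to $1$ at $p$ and to $\beta$ at every other place. The compact set
\[
x_\Lambda:=G(\BQ)\beta^{(p)}K_p\subset X
\]
depends only on $\Lambda$, and it lies over $[\Lambda]$. Let $\mu_p$ be the average, with respect to $\BP_p$, of the $K_p$-invariant probability measures on the sets $x_\Lambda$.

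If $b\in\BQ^\times$ is a unit at $p$, we put $\Lambda*b:=\Lambda(Ca(b))$. This lattice has the same completion at $p$ as $\Lambda a(b)$.

\begin{lem}\label{lem:inv}
The sequence $\mu_p$ is tight, and its limit points are invariant under $a(\BQ^\times)$.
\end{lem}

\begin{proof}
Tightness follows from Lemma \ref{lem:first}. Let $b$ be a unit at $p$, and let $\beta'$ be a basis matrix of $\Lambda*b$. The rational matrix $\gamma=\beta'(\beta a(b))^{-1}$ lies in $\GL_d(\BZ_p)$, and $\gamma\beta^{(p)}a(b)\in\beta'^{(p)}K_p$. Hence $x_\Lambda a(b)=x_{\Lambda*b}$, and $\mu_p$ is invariant under $a(b)$ by (H1). A given $b$ is a unit at all large $p$.
\end{proof}

\subsection{Reduction Step 3: A criterion for uniformity}

Let $\ft\subset\gl_d(\BR)$ be the algebra of diagonal matrices.

\begin{prop}\label{prop:rigid}
Let $\mu$ be an $a(\BQ^\times)$-invariant probability measure on $X$. Suppose that $\mu$-almost every point $G(\BQ)g$ has the following properties.
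\begin{itemize}
\item[(i)] The subspace $g_\infty\ft g_\infty^{-1}$ is not defined over $\BQ$.
\item[(ii)] There is no proper Lie subalgebra $\fh\subset\gl_d(\BQ)$, containing the scalars, such that $g_vYg_v^{-1}\in\fh\otimes\BQ_v$ for all places $v$.
\end{itemize}
Then the image of $\mu$ in $\CL$ is $m_\CL$.
\end{prop}

We prove this in Section 5. For a limit point of $\mu_p$, property (i) will follow from Lemma \ref{lem:first}, and property (ii) is the subject of Section 6.

\section{Summary of results from ergodic theory}

Let $\mu$ be an $a(\BQ^\times)$-invariant probability measure on $X$. We put $a_0=a(2)$ and $Rx=xa_0$. Let
\[
U=U_\infty\times U_2\subset G(\BR)\times G(\BQ_2)
\]
be the group of those $u$ for which $a_0^{-n}ua_0^n\to1$ as $n\to+\infty$. After ordering the $e_i$, its factors are two opposite unipotent triangular groups. It acts freely on $X$, because a non-trivial element of $G(\BQ)$ is non-trivial at every place.

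If $w\in G(\BA)$ and $a_0^{-n}wa_0^n\to1$ along some sequence $n\to+\infty$, then $w\in U$. At $\infty$ and $2$ one sees this on the matrix entries. At an odd prime $q$ we have $a_0\in K_q$, which forces $w_q=1$.

\subsection{Leafwise measures}

We refer to \cite[Sections 6 and 7]{EL10} for the following facts. There are an $a(\BQ^\times)$-invariant conull set $X_1$ and a measurable family of non-zero Radon measures $\mu_x$ on $U$, for $x\in X_1$. They are defined up to scalars, and they describe the conditional measures of $\mu$ along the orbits $u\mapsto xu$. Write $z(x)$ for the proportionality class of $\mu_x$.
\begin{itemize}
\item[(L1)] If $x,xu\in X_1$, then $z(x)$ is the left translate of $z(xu)$ by $u$.
\item[(L2)] The class $z(xa(b))$ is the image of $z(x)$ under $u\mapsto a(b)^{-1}ua(b)$.
\item[(L3)] If $X'$ is conull, then for almost every $x$ we have $xu\in X'$ for $\mu_x$-almost every $u$.
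\item[(L4)] If almost every $\mu_x$ is right invariant under a fixed closed subgroup $V\subset U$, then $\mu$ is $V$-invariant.
\end{itemize}

The group $A:=\BR^\times\times\BQ_2^\times$ acts on $U$ by conjugation through $a$, and hence on the standard Borel space of classes of measures. By Varadarajan's theorem \cite[Theorem 2.1.19]{Zi84}, this space embeds equivariantly in a compact metric space $Z$ on which $A$ acts continuously. We view $z$ as a map to $Z$. Its law is invariant under $\BQ^\times$ by (L2). Since $\BQ^\times$ is dense in $A$, the law of $z$ is invariant under all of $A$. Let $\CZ$ be the $R$-invariant $\sigma$-algebra generated by $z$.

\subsection{Relative entropy}

All partitions below are countable and have finite entropy. We write $P_m^n=\bigvee_{i=m}^nR^{-i}P$ and
\[
h(P\mid\CZ):=H(P\mid P_1^\infty\vee\CZ)=\lim_{n\to\infty}\frac1nH(P_0^{n-1}\mid\CZ).
\]
We write $h(P)$ for the same quantity without $\CZ$. By the Shannon--McMillan--Breiman theorem \cite{Pa69}, the functions $-n^{-1}\log\mu(P_0^{n-1}(x))$ converge almost everywhere to a function with integral $h(P)$. Here $R$ need not be ergodic.

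The next lemma is a relative form of a construction of Rokhlin and Sinai \cite{RS61}.

\begin{lem}\label{lem:RS}
Let $P^{(1)}=P,P^{(2)},P^{(3)},\dots$ be partitions, and let $\delta>0$. There are integers $1=n_1<n_2<\cdots$ such that
\[
H\Big(P\ \Big|\ \CZ\vee\bigvee_{j\geq1}(P^{(j)})_{n_j}^\infty\Big)\geq h(P\mid\CZ)-\delta.
\]
\end{lem}

\begin{proof}
For partitions $Q$ and $S$, put $h_n=H(Q\mid Q_1^\infty\vee S_n^\infty\vee\CZ)$. We claim that $h_n\to h(Q\mid\CZ)$. The sequence is non-decreasing and at most $h(Q\mid\CZ)$, and we may assume that $S$ refines $Q$. By the chain rule,
\begin{align*}
h_1+\cdots+h_n&=H(Q_0^{n-1}\mid S_n^\infty\vee\CZ)\\
&\geq nh(S\mid\CZ)-H(S_0^{n-1}\mid Q_0^{n-1}\vee\CZ)=nh(Q\mid\CZ)+o(n).
\end{align*}
This proves the claim.

Given $n_1,\dots,n_j$, apply the claim to $Q=\bigvee_{i\leq j}R^{-(n_i-1)}P^{(i)}$ and $S=P^{(j+1)}$. For large $n_{j+1}$, the mutual information of $Q$ and $S_{n_{j+1}}^\infty$, given $Q_1^\infty\vee\CZ$, is less than $2^{-j}\delta$. Since $Q$ refines $P$, the same bound holds for the mutual information of $P$ and $S_{n_{j+1}}^\infty$, given $Q_1^\infty\vee\CZ$. Now sum over $j$ and use martingale convergence.
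\end{proof}

\subsection{Unipotent flows}

Let $G_S=G(\BR)\times G(\BQ_2)$ and $\Gamma=G(\BZ[1/2])$. Then $\Gamma\backslash G_S$ is the quotient of $X$ by $\prod_{q>2}K_q$. We use the theorem of Ratner \cite{Ra95} and Margulis--Tomanov \cite{MT94} in the arithmetic form given by Tomanov.

\begin{thm}\cite[Theorem 2]{To00}\label{thm:ratner}
Let $V\subset G_S$ be generated by one-parameter unipotent subgroups, and let $\sigma$ be a $V$-invariant ergodic probability measure on $\Gamma\backslash G_S$. Then there are a connected $\BQ$-subgroup $M\subset G$, a subgroup $M'$ of finite index in $M(\BR)\times M(\BQ_2)$, and $g\in G_S$, such that $gVg^{-1}\subset M'$ and $\sigma$ is the $g^{-1}M'g$-invariant probability measure on $\Gamma M'g$.
\end{thm}

\section{Measures invariant under the rational torus}

In this section we prove Proposition \ref{prop:rigid}. Its hypotheses pass to almost every ergodic component, so we assume that $\mu$ is ergodic under $a(\BQ^\times)$.

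Let $I(x)\subset U$ be the stabilizer of $z(x)$ under left translations. It is a closed subgroup, and it depends measurably on $z(x)$. By ergodicity, it is either almost surely trivial or almost surely non-trivial.

\subsection{The case of a non-trivial stabilizer}

The argument for the next lemma is standard; compare \cite{EK05}.

\begin{lem}\label{lem:unip}
If $I(x)$ is almost surely non-trivial, then for some $v\in\{\infty,2\}$ the measure $\mu$ is invariant under a non-trivial algebraic subgroup $V\subset U_v$ which is normalized by $a(\BQ_v^\times)$.
\end{lem}

\begin{proof}
Let $\theta_v$ be the automorphism of $U$ which is $u\mapsto a_0^{-1}ua_0$ on $U_v$ and the identity on the other factor. It is induced by an element of $A$, so it preserves the law of $I=I(x)$ on the compact space of closed subgroups of $U$. By Poincar\'e recurrence, almost surely $I$ is a limit point of $\theta_v^nI$, both as $n\to+\infty$ and as $n\to-\infty$.

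If $(u_\infty,u_2)\in I$, then $\theta_\infty^n(u_\infty,u_2)\to(1,u_2)$, so $(1,u_2)\in I$. Hence $I$ contains a non-trivial element $\exp\xi$ of one factor $U_v$. If $v=\infty$, we contract $\exp(\BZ\xi)$ by $\theta_v$. If $v=2$, we expand $\exp(\BZ_2\xi)$ by $\theta_v^{-1}$. In both cases, passing to the limit shows that $I\supset\exp(\BQ_v\xi')$ for some $\xi'\neq0$.

Let $V_v(x)$ be the group generated by all subgroups $\exp(\BQ_v\xi')$ of $I(x)\cap U_v$. It is algebraic. The law of its Lie algebra, on a Grassmannian, is invariant under $\theta_v$. A recurrent point of $\theta_v$ has a Pl\"ucker vector which is a weight vector for $a$. Thus $V_v(x)$ is normalized by $a(\BQ_v^\times)$. By (L2) and ergodicity, it is almost surely equal to a fixed group. We choose $v$ so that this group $V$ is non-trivial.

Left translation by $V$ multiplies $\mu_x$ by a continuous homomorphism $\chi_x:V\to\BR_{>0}$. We have $\chi_{R^{-n}x}=\chi_x\circ\theta_v^n\to1$, so $\chi_x=1$ by recurrence. By (L1) we have $V_v(xu)=u^{-1}V_v(x)u$, so (L3) shows that $\mu_x$ is supported on the normalizer of $V$. A left $V$-invariant measure on this normalizer is an integral of Haar measures on cosets $Vu=uV$, and so it is right $V$-invariant. Now apply (L4).
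\end{proof}

\subsection{The case of a trivial stabilizer}

In this subsection we assume that $I(x)$ is trivial for all $x\in X_1$. We will show that property (i) then fails almost everywhere.

Fix a Borel section $s:X\to G(\BA)$ which maps compact sets to relatively compact sets, and fix a compact set $\Omega\subset X$. Implied constants may depend on $\Omega$. For almost every $x\in\Omega$, the first return time $n\geq 1$ to $\Omega$ is finite, and
\[
s(x)a_0^n=\gamma\, s(R^nx)\quad\text{with }\gamma\in G(\BQ).
\]
Partition $\Omega$ according to the pair $(n,\gamma)$ and the analogous pair for $R^{-1}$. Adding the atom $X\setminus\Omega$, we obtain a partition $P$. For given $n$, the matrix $\Ad\gamma$ has height $e^{O(n)}$, so $\gamma$ takes $e^{O(n)}$ values. The return time is integrable by Kac's lemma. Hence $P$ has finite entropy.

Suppose that $x,y\in\Omega$ lie in the same atom of $P_0^{N-1}$. Then their successive return times agree, up to and including the first one which is at least $N$, and so do the corresponding elements $\gamma$. At each of these return times $n$, we therefore have
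\begin{equation}\label{eq:shadow}
a_0^{-n}\,s(x)^{-1}s(y)\,a_0^n=s(R^nx)^{-1}s(R^ny)\in s(\Omega)^{-1}s(\Omega).
\end{equation}
The same holds in negative time.

\begin{lem}\label{lem:zero}
We have $h(P\mid\CZ)=0$.
\end{lem}

\begin{proof}
Fix a left invariant metric on $G(\BA)$. For $j\geq2$, let $P^{(j)}$ be the refinement of $P$ by a finite partition of $\Omega$ into sets whose images under $s$ have diameter less than $1/j$. By Lemma \ref{lem:RS}, it suffices to show that $P$ is measurable, up to null sets, with respect to
\[
\CA=\CZ\vee\bigvee_j(P^{(j)})_{n_j}^\infty
\]
for every sequence $1=n_1<n_2<\cdots$.

After removing a null set, we may assume that an orbit which meets $\Omega$ does so at arbitrarily large times. Let $x,y\in X_1$ lie in the same atom of $\CA$. If their orbits miss $\Omega$, both lie in the atom $X\setminus\Omega$. Otherwise, let $n_0\geq1$ be a common visit to $\Omega$, and put $w=s(R^{n_0}x)^{-1}s(R^{n_0}y)$. By \eqref{eq:shadow} and the choice of the $P^{(j)}$, we have $a_0^{-n}wa_0^n\to1$ along the return times. Hence $w\in U$, and $y=xu$ with $u\in U$. Since $z(y)=z(x)$, property (L1) gives $u\in I(x)$, so $y=x$. In both cases the atom of $\CA$ determines the atom of $P$.
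\end{proof}

There are exponentially many primes below $e^{\epsilon N}$, whereas Lemma \ref{lem:zero} leaves room for only subexponentially many orbit segments of length $N$ over a given point of $Z$. The next lemma exploits this. We let $\Ad$ denote the action of $G$ on $\gl_d$.

\begin{lem}\label{lem:return}
There is $\kappa>0$, depending only on the $e_i$, such that the following holds for almost every $x\in\Omega$. Put $g=s(x)$. For every rational $\epsilon>0$ and all large $N$, there are $\eta\in G(\BQ)$ and a prime $q\geq e^{\epsilon N}$ such that:
\begin{itemize}
\item[(a)] $\Ad\eta$ has height at most $e^{\kappa\epsilon N}$;
\item[(b)] $\Ad\eta=\Ad(g_\infty\tau g_\infty^{-1})+O(2^{-N})$, where $\tau\in G(\BR)$ is diagonal and lies in a fixed compact set;
\item[(c)] exactly $d$ of the elementary divisors of $\Ad\eta$ over $\BZ_q$ are units.
\end{itemize}
\end{lem}

\begin{proof}
Fix $\epsilon,\delta>0$. Let $Q$ be a finite partition of $Z$ into sets whose boundaries are null for the law of $z$. We also view $Q$ as a partition of $X$. For every $n\geq 1$, we have
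\[
h(P\vee Q)-h(Q)\leq \frac1n H(P_0^{n-1}\mid Q).
\]
By Lemma \ref{lem:zero}, we can choose first $n$ and then $Q$ so that this is less than $\epsilon\delta/10$.

Choose $\vartheta>0$ so small that at most $e^{\epsilon N/10}$ words of length $N$ in the alphabet $Q$ differ from a given word in at most $\vartheta N$ places. Let $Z_\rho$ be the set of points of $Z$ whose $\rho$-neighbourhood meets two atoms of $Q$. Choose $\rho>0$ so that $z^{-1}(Z_\rho)$ has measure less than $\vartheta\delta$.

Let $X_0$ be the set of $x\in\Omega\cap X_1$ such that, for all $N\geq N_0$,
\begin{gather}
\mu\big((P\vee Q)_0^{N-1}(x)\big)\geq e^{-\epsilon N/10}\mu\big(Q_0^{N-1}(x)\big)>0,\label{eq:smb}\\
\#\{0\leq i<N:\ z(R^ix)\in Z_\rho\}\leq\vartheta N,\label{eq:bdry}
\end{gather}
and such that the same holds with $R^{-1}$ in place of $R$. The Shannon--McMillan--Breiman theorem, the ergodic theorem and Markov's inequality give $\mu(\Omega\setminus X_0)<5\delta$ if $N_0$ is large.

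Since $Z$ is compact, there is a neighbourhood $W$ of $1$ in $A$ whose elements move every point of $Z$ by less than $\rho$. By Chebyshev's estimate and the pigeonhole principle, there is a set $\CS_N$ of primes in $[e^{\epsilon N},2e^{\epsilon N}]$, all of whose ratios lie in $W$, with
\[
\#\CS_N\gg_{W,\epsilon} e^{\epsilon N}/N.
\]
Let $E_N$ be the set of $x\in X_0$ for which there are no distinct $q,q'\in\CS_N$ such that $xa(q/q')$ lies in the same atom of $P_{1-N}^{N-1}$ as $x$.

Let $N\geq N_0$ and $y\in X_1$. Consider the primes $q\in\CS_N$ with $ya(q)\in E_N$. By the definition of $E_N$, different primes give different atoms of $P_{1-N}^{N-1}$. On the other hand, by (L2) the images in $Z$ of the $R$-orbits of these points stay within $\rho$ of each other at all times. By \eqref{eq:bdry}, the points lie in at most $e^{\epsilon N/10}$ atoms of $Q_0^{N-1}$. By \eqref{eq:smb}, they lie in at most $e^{2\epsilon N/10}$ atoms of $P_0^{N-1}$. The same holds in negative time. Hence there are at most $e^{4\epsilon N/10}$ such primes. Integrating over $y$ and using the invariance of $\mu$, we get
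\[
\mu(E_N)\leq e^{4\epsilon N/10}/\#\CS_N.
\]
This is summable in $N$. So almost every $x\in X_0$ lies outside $E_N$ for all large $N$.

For such $x$ and $N$, choose $q\neq q'$ so that $y=xa(q/q')$ lies in the same atom of $P_{1-N}^{N-1}$ as $x$. In particular $y\in\Omega$. Put
\[
\eta:=s(x)\,a(q/q')\,s(y)^{-1}\in G(\BQ).
\]
Since $s(\Omega)$ is relatively compact, (a) holds. For large $N$, the components of $s(x)$ and $s(y)$ at $q$ lie in $K_q$. So the elementary divisors of $\Ad\eta$ at $q$ are the numbers $q^{e_i-e_j}$, which gives (c).

Finally, let $w$ be the real component of $s(x)^{-1}s(y)$, represented by a matrix of determinant $\pm1$. By \eqref{eq:shadow} in both directions of time, its off-diagonal entries are $O(2^{-N})$. Since $g_\infty^{-1}\eta g_\infty=a(q/q')w^{-1}$ and $1/2\leq q/q'\leq2$, we get (b). As $\delta$ was arbitrary, the lemma follows.
\end{proof}

\begin{lem}\label{lem:rational}
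If $x$ satisfies the conclusion of Lemma \ref{lem:return}, then $\ft_g:=g_\infty\ft g_\infty^{-1}$ is defined over $\BQ$.
\end{lem}

\begin{proof}
Let $J$ be a large integer, and then let $\epsilon$ be a small positive rational number, both depending only on the $e_i$. For $0\leq j\leq d^2$ put $\epsilon_j=J^j\epsilon$. For large $N$, let $\eta_j$ and $q_j$ be given by Lemma \ref{lem:return} for $\epsilon_j$, and put $\xi_j=\Ad\eta_j-1$.

Give $\gl_d(\BR)$ the inner product for which the conjugates by $g_\infty$ of the matrix units are orthonormal. By (b), we have $\xi_j=\xi_j'+O(2^{-N})$, where the $\xi_j'$ are bounded, symmetric, commute with each other, and vanish on $\ft_g$.

The commutators $[\xi_i,\xi_j]$ are $O(2^{-N})$, and by (a) their denominators are at most $2^{N/2}$. So they vanish. Next we show that $\ker\xi_j^2=\ker\xi_j$. Otherwise, Cramer's rule gives an integral vector $y$ with $\xi_j^2y=0\neq\xi_jy$, such that $\|y\|$ and $\|\xi_jy\|^{-1}$ are at most $e^{O(\epsilon_jN)}$. But
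\[
\|\xi_j'y\|^2=\langle(\xi_j')^2y,y\rangle\ll2^{-N}\|y\|^2,
\]
so that $\|\xi_jy\|\ll2^{-N/2}\|y\|$. This is a contradiction for small $\epsilon$.

Let $\Pi_j$ be the projection onto the kernel of $\xi_j$ along its image, and let $\Theta_j=\Pi_0\cdots\Pi_j$. These are commuting rational projections of height at most $e^{\kappa'\epsilon_jN}$, where $\kappa'$ does not depend on $J$ or $\epsilon$. From $1-\Pi_j=(\xi_j+\Pi_j)^{-1}\xi_j$ we obtain, for small $\epsilon$,
\begin{equation}\label{eq:close}
\|\Theta_jy-y\|\leq2^{-N/2}\|y\|\qquad(y\in\ft_g).
\end{equation}
In particular, each $\Theta_j$ has rank at least $d$.

The ranks are non-increasing, so $\Theta_j=\Theta_{j+1}$ for some $j<d^2$. Then $\Ad\eta_{j+1}$ commutes with $\Theta_j$ and is the identity on its image. We take $J>\kappa'$, so that $\Theta_j$ is integral at $q=q_{j+1}$. It therefore splits $\gl_d(\BZ_q)$ into a direct sum, with respect to which $\Ad\eta_{j+1}$ is block diagonal, with the identity as one block. By (c), the rank of $\Theta_j$ is at most $d$.

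Thus the image $\ff_N$ of $\Theta_j$ is a rational subspace of dimension $d$. By \eqref{eq:close}, it is within $O(2^{-N/2})$ of $\ft_g$ in the Grassmannian. For small $\epsilon$, it has an integral Pl\"ucker vector of norm at most $2^{N/10}$. If $\ff_N\neq\ff_{N+1}$, their distance is therefore $\gg2^{-N/5}$, which is impossible for large $N$. So $\ff_N$ is eventually constant, and it spans $\ft_g$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rigid}]
By Lemmas \ref{lem:return} and \ref{lem:rational} and hypothesis (i), the group $I(x)$ is almost surely non-trivial. Let $V\subset G(\BQ_v)$ be given by Lemma \ref{lem:unip}. For $g\in G(\BA)$, let $L(g)$ be the smallest $\BQ$-subgroup of $G$ whose $\BQ_v$-points contain $g_vVg_v^{-1}$. Its Lie algebra $\fl(g)$ is non-zero. For $\gamma\in G(\BQ)$ and $b\in\BQ^\times$, we have
\[
L(\gamma ga(b))=\gamma L(g)\gamma^{-1}.
\]
Hence, for each place $v'$, the formula $G(\BQ)g\mapsto\Ad(g_{v'}^{-1})\fl(g)$ defines an equivariant Borel map from $X$ to a union of Grassmannians over $\BQ_{v'}$. Apply Poincar\'e recurrence to some $a(b)$ with $|b|_{v'}\neq1$. As in Lemma \ref{lem:unip}, we find that the values of this map are almost surely stable under $a(\BQ_{v'}^\times)$.

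So $g_{v'}Yg_{v'}^{-1}$ normalizes $\fl(g)\otimes\BQ_{v'}$ for every $v'$. By hypothesis (ii), the normalizer of $\fl(g)$ in $\gl_d(\BQ)$ is everything. Since $G$ is simple, $L(g)=G$ almost surely.

Now decompose the image of $\mu$ in $\Gamma\backslash G_S$ into $V$-ergodic components, and apply Theorem \ref{thm:ratner}. At each point of $\Gamma M'g$, the group $L$ is conjugate to a subgroup of $M$. Hence $M=G$ for almost every component. A subgroup of finite index in $G_S$ contains the image of $\SL_d(\BR)$. Therefore the image of $\mu$ in $\CL$ is $\SL_d(\BR)$-invariant.
\end{proof}

\section{Estimating the mass near intermediate subgroups}

In this section $p$ is large, $\Lambda$ lies in the support of $\BP_p$, and $B$ denotes a power of $2$ with
\begin{equation}\label{eq:range}
B_0\leq B\leq(\log p)^{3/2},
\end{equation}
where $B_0$ is a sufficiently large constant.

Let $\fh\subset\gl_d(\BQ)$ be a subspace, and let $h\geq1$. We say that $(\Lambda,\fh)$ has \emph{size at most $h$} if $\Lambda$ has a basis matrix $\beta$ such that $\|p^{-k/d}\beta\|\leq e^h$, and such that $\beta\fh\beta^{-1}$ is spanned by integral matrices with entries of absolute value at most $e^h$.

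For $q\neq p$, let $\fh_q\subset\gl_d(\BF_q)$ be the reduction of $\fh\cap\gl_d(\BZ)$. We say that $q$ is \emph{aligned} for $\fh$ if the reduction of $Y$ lies in $\fh_q$. Let $\delta_B(\fh)$ be the proportion of the primes in $(B,2B]$ that are not aligned.

We write $\fc(\fh)$ for the commutant of $\fh$ in the algebra of rational matrices. A Lie subalgebra is called irreducible if it acts irreducibly on $\BQ^d$. We call it \emph{special} if it is proper, irreducible, and contains its commutant.

For $0\leq j\leq d^2$ put
\[
\alpha_j=2^{-j-2},\qquad \varepsilon_j=3^{-j}/5.
\]
We define the following sets of lattices.
\begin{itemize}
\item $\CE_{\mathrm{red}}(B)$ consists of those $\Lambda$ for which there is a reducible subalgebra $\fh$ with $\delta_B(\fh)\leq1/2$, such that $(\Lambda,\fh)$ has size at most $B^{1/2}$.
\item $\CE_j(B)$ consists of those $\Lambda$ for which there is a special subalgebra $\fh$ with $\dim[\fh,\fh]=j$ and $\delta_B(\fh)\leq\varepsilon_j$, such that $(\Lambda,\fh)$ has size at most $B^{\alpha_j}$.
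\end{itemize}

\begin{thm}\label{thm:avoid}
Uniformly for large $p$ and for $B$ in the range \eqref{eq:range}, we have
\[
\BP_p(\CE_{\mathrm{red}}(B))\ll B^{-1},\qquad \BP_p(\CE_j(B))\ll B^{-\alpha_j}\quad(0\leq j\leq d^2).
\]
\end{thm}

We begin with some linear algebra. For $b\in\BQ^\times$ we put $\fh^b=a(b)^{-1}\fh a(b)$.

\begin{lem}\label{lem:cramer}
Suppose that $(\Lambda,\fh)$ and $(\Lambda,\fh')$ have size at most $h$.
\begin{itemize}
\item[(a)] The spaces $\fh+\fh'$, $\fh\cap\fh'$ and $\fc(\fh)$, the unital associative algebra generated by $\fh$, and the radical of this algebra, all have size $O(h)$ with respect to $\Lambda$.
\item[(b)] For all but $O(h)$ primes $q$, we have $(\fh\cap\fh')_q=\fh_q\cap\fh'_q$, and the normalizer of $\fh_q$ in $\gl_d(\BF_q)$ is the reduction of the normalizer of $\fh$.
\item[(c)] If $b\in\BQ^\times$ is a unit at $p$ of height at most $e^h$, then $(\Lambda*b,\fh^b)$ has size $O(h)$.
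\end{itemize}
\end{lem}

\begin{proof}
The matrix $p^{-k/d}\beta$ has determinant $\pm1$, so its inverse has norm $e^{O(h)}$. Hence two basis matrices as in the definition differ by an element of $\GL_d(\BZ)$ of height $e^{O(h)}$, and we may use a common one.

In this basis, each space in (a) and (b) is obtained in boundedly many steps by taking kernels and images of integral matrices of bounded dimensions and height $e^{O(h)}$. For the radical, we use that it is the kernel of the trace form. So (a) follows from Cramer's rule. These operations commute with reduction modulo $q$, unless $q$ divides one of boundedly many non-zero minors. Since $\beta\in\GL_d(\BZ_q)$ for $q\neq p$, this gives (b).

For (c), there is an integer $1\leq n\leq e^{O(h)}$ with $n\Lambda a(b)\subset\Lambda*b\subset n^{-1}\Lambda a(b)$. By the Hermite normal form, $\Lambda*b$ has a basis matrix $\gamma\beta a(b)$ with $\gamma$ of height $e^{O(h)}$. In this basis, $\fh^b$ becomes $\gamma(\beta\fh\beta^{-1})\gamma^{-1}$.
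\end{proof}

\begin{lem}\label{lem:special}
\begin{itemize}
\item[(a)] If $\fh$ is special, then $\fc(\fh)$ is a field, $\fh=[\fh,\fh]\oplus\fc(\fh)$, and $\fh$ is its own normalizer in $\gl_d(\BQ)$.
\item[(b)] Let $\fk$ be a subalgebra with $\delta_B(\fk)\leq1/2$, such that $(\Lambda,\fk)$ has size at most $B^{1/2}$. Then $\fc(\fk)$ is commutative. If moreover $\fk$ is irreducible and does not contain $\mathfrak{sl}_d(\BQ)$, then $\fk+\fc(\fk)$ is special, with derived algebra $[\fk,\fk]$.
\end{itemize}
\end{lem}

\begin{proof}
(a) An irreducible algebra is reductive. Here its center is $\fc(\fh)$, which is a field by Schur's lemma. Let $\xi$ normalize $\fh$. After subtracting an element of the semisimple algebra $[\fh,\fh]$, we may assume that $\xi$ commutes with $[\fh,\fh]$. It induces a derivation of the number field $\fc(\fh)$, and this derivation must vanish. Hence $\xi\in\fc(\fh)$.

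(b) The $e_i$ are distinct modulo each prime $q>B_0$. If such a prime is aligned, then every $q$-integral element of $\fc(\fk)$ is diagonal modulo $q$. In a suitable basis of $\Lambda$, the algebra $\fc(\fk)$ is spanned by integral matrices of height $e^{O(B^{1/2})}$. Their commutators are divisible by all aligned primes in $(B,2B]$. The product of these primes exceeds $e^{B/3}$, so the commutators vanish. The last assertion follows at once.
\end{proof}

The reducible algebras are controlled by the first moment.

\begin{lem}\label{lem:red}
We have $\BP_p(\CE_{\mathrm{red}}(B))\ll B^{-1}$.
\end{lem}

\begin{proof}
Put $h=B^{1/2}$, and let $\fh$ be as in the definition of $\CE_{\mathrm{red}}(B)$. We claim that there is a non-zero matrix $\xi$, integral of height $e^{O(h)}$ in the basis $\beta$, whose image lies in a proper $\fh$-stable subspace $W\subset\BQ^d$.

If the associative algebra generated by $\fh$ has a non-zero radical $\mathfrak r$, we take $W=\BQ^d\mathfrak r$ and $\xi\in\mathfrak r$. Otherwise $\BQ^d$ is a semisimple module which is not simple. By Lemma \ref{lem:special}, $\fc(\fh)$ is then a product of at least two fields. It is generated by a combination $\xi_0$ of its spanning matrices with bounded integer coefficients. We take $\xi=F(\xi_0)$, where $F$ is a monic irreducible factor of the minimal polynomial of $\xi_0$, and $W=\BQ^d\xi$. The coefficients of $F$ are integers of size $e^{O(h)}$, so the claim follows.

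A non-zero row $x$ of $\beta\xi$ lies in $\Lambda\cap W$ and has length at most $T=e^{O(h)}p^{k/d}$. By \eqref{eq:range} we have $T<p$. For each aligned $q\in(B,2B]$, the reduction of $W\cap\BZ^d$ is a proper $Y$-stable subspace of $\BF_q^d$. So it lies in a coordinate hyperplane, and $q\mid x_1\cdots x_d$. Hence some coordinate of $x$ is divisible by a product of distinct primes in $(B,2B]$ which exceeds $e^{B/(3d)}$.

There are $e^{O(B/\log B)}$ such products. Counting separately the vectors with a zero coordinate, we see that the number of possible $x$ is $O(T^{d-1}+e^{-B/(4d)}T^d)$. By (H2) and \eqref{eq:range},
\[
\BP_p(\CE_{\mathrm{red}}(B))\ll e^{O(B^{1/2})}\big(p^{-k/d}+e^{-B/(4d)}\big)\ll B^{-1}.\qedhere
\]
\end{proof}

Next we show that alignment cannot persist at all scales. This is the only place where (H3) is used. We need a theorem of \'E. Cartan, proved in \cite{GQS67}: \emph{an irreducible Lie subalgebra of $\gl_d(\BC)$ which contains a matrix of rank one is the special linear algebra or a symplectic algebra, or the sum of one of these with the scalars.}

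\begin{lem}\label{lem:exact}
There is $c_0>0$ with the following property. If $\fh$ is special and $(\Lambda,\fh)$ has size at most $c_0\log p$, then $Y\notin\fh$, and the product of the aligned primes is at most $p^{O(1)}$.
\end{lem}

\begin{proof}
Suppose that $Y\in\fh$. The field $\fc(\fh)$ then consists of rational diagonal matrices, so it is $\BQ$. Hence $\fh\otimes\BC$ is irreducible.

Assume first that the differences $e_i-e_j$ are distinct. Then $\fh$ is spanned by diagonal matrices and by some of the matrix units $E_{ij}$. By irreducibility, the directed graph of these pairs $(i,j)$ is strongly connected. Taking brackets along paths, we find that $\fh$ contains every $E_{ij}$ with $i\neq j$. So $\fh=\gl_d(\BQ)$, a contradiction.

Now assume the first alternative of (H3). The matrix $pY$ maps $\Lambda$ into $p\BZ^d$, and $p\BZ^d/p\Lambda$ has order $p$. So $pY$ induces an endomorphism of $\Lambda/p\Lambda$ of rank at most one. This endomorphism is not zero, since otherwise $C$ would be stable under $Y$ and would be a coordinate hyperplane.

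By elimination theory, the condition that a subspace of given dimension contains a matrix of rank one over the algebraic closure is defined, over every field, by a fixed finite set of homogeneous integral polynomials in the Pl\"ucker coordinates. Their values at the primitive Pl\"ucker vector of $\beta\fh\beta^{-1}$ are divisible by $p$ and have size $p^{O(c_0)}$. For small $c_0$, they vanish. By Cartan's theorem, $d\geq4$ and $\fh$ is the algebra of infinitesimal similitudes of a symplectic form $\omega$.

The form $\omega$ is determined up to a scalar by linear equations. By Cramer's rule, we can take its matrix in the basis $\beta$ to be integral of height $p^{O(c_0)}$. For small $c_0$, its determinant is prime to $p$, so $\Lambda\otimes\BZ_p$ is self-dual. The dual of $\BZ_p^d$ is therefore a sublattice of index $p$ in $\Lambda\otimes\BZ_p$. Since $Y\in\fh$, the form $\omega$ pairs each coordinate vector with exactly one other. So this dual is spanned by multiples of the coordinate vectors. By (H3) it lies in $p\BZ_p^d$, which has index $p^{d-1}$ in $\Lambda\otimes\BZ_p$. This is a contradiction.

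Hence $Y\notin\fh$. The primitive Pl\"ucker vector $w$ of $\fh$ in the standard basis has size $p^{O(1)}$, and every aligned prime divides the non-zero integral vector $w\wedge Y$.
\end{proof}

We now measure how the height of $\fh$ changes under the torus. Let $H(\Lambda,\fh)$ be the covolume of $\fh\cap\End(\Lambda)$ in $\fh\otimes\BR$, for the Hilbert--Schmidt norm. Since $\End(\Lambda)=\beta^{-1}\gl_d(\BZ)\beta$, we have
\begin{equation}\label{eq:H}
|\log H(\Lambda,\fh)|\ll h\quad\text{if $(\Lambda,\fh)$ has size at most $h$.}
\end{equation}
Fix $j$ and put $r=\lceil B^{\alpha_j}\rceil$. Let
\begin{equation}\label{eq:b}
b=\frac{q_1\cdots q_r}{q_1'\cdots q_r'},
\end{equation}
where the $q_i$ and $q_i'$ are independent uniform random primes in $(2B,4B]$. By \eqref{eq:range}, $b$ is a unit at $p$.

\begin{lem}\label{lem:drift}
Let $\fh$ be special, with $\delta_{2B}(\fh)>\varepsilon_j$, and suppose that $(\Lambda,\fh)$ has size at most $B^{\alpha_j}$. Then the probability that $(\Lambda*b,\fh^b)$ has size at most $B^{\alpha_j}$ is $O(1/r)$.
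\end{lem}

\begin{proof}
Let $w=\sum_nw_n$ be the primitive Pl\"ucker vector of $\fh$, decomposed into weight vectors, so that $w(b)=\sum_nb^nw_n$ is a Pl\"ucker vector of $\fh^b$. We have
\[
H(\Lambda,\fh)=\|w\|_{\Lambda,p}\prod_{v\neq p}\|w\|_v.
\]
Here $\|\cdot\|_\infty$ is the Euclidean norm, $\|\cdot\|_q$ is the maximum norm, and $\|\cdot\|_{\Lambda,p}$ is the norm defined by the lattice $\End(\Lambda\otimes\BZ_p)$. By the product formula, the same expression holds with any rational Pl\"ucker vector. Since $\|w(b)\|_{\Lambda*b,p}=\|w\|_{\Lambda,p}$, we get
\[
\Phi(b):=\log\frac{H(\Lambda*b,\fh^b)}{H(\Lambda,\fh)}
=\sum_{q\neq p}\varphi_q(\log|b|_q)+O(|\log b|),
\]
where
\[
\varphi_q(y)=\max_n\big(ny+\log\|w_n\|_q\big).
\]
We have $\varphi_q(0)=0$, $\varphi_q(y)\ll|y|$ and $\varphi_q(y)+\varphi_q(-y)\geq0$. If two of the $w_n$ are non-zero modulo $q$, then
\begin{equation}\label{eq:gain}
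\varphi_q(\log q)+\varphi_q(-\log q)\geq\log q.
\end{equation}
If only one of them is non-zero modulo $q$, then $Y$ normalizes $\fh_q$. By Lemmas \ref{lem:cramer}(b) and \ref{lem:special}(a), such a prime is aligned, with $O(B^{\alpha_j})$ exceptions. So \eqref{eq:gain} holds for a proportion at least $\varepsilon_j/2$ of the primes in $(2B,4B]$.

Consequently, the independent random variables
\[
\zeta_i=\varphi_{q_i}(-\log q_i)+\varphi_{q_i'}(\log q_i')\qquad(1\leq i\leq r)
\]
have mean at least $\frac12\varepsilon_j\log B$, and they are $O(\log B)$. Since $\alpha_j\leq1/4$, the $2r$ primes are distinct outside an event of probability $O(r^2B^{-1}\log B)=O(1/r)$. When they are distinct, we have $\Phi(b)=\sum_i\zeta_i+O(r)$. By Chebyshev's inequality,
\[
\Phi(b)\geq\tfrac15\varepsilon_j\,r\log B
\]
outside an event of probability $O(1/r)$. On the other hand, if both pairs have size at most $B^{\alpha_j}$, then $\Phi(b)\ll r$ by \eqref{eq:H}. For $B\geq B_0$ these two bounds are incompatible.
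\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:avoid}]
The first bound is Lemma \ref{lem:red}. We prove the second by induction on $j$.

Let $\CE_j'(B)$ be defined in the same way as $\CE_j(B)$, with the additional condition $\delta_{2B}(\fh)>\varepsilon_j$. Let $\Lambda\in\CE_j(B)$, with algebra $\fh$. By Lemma \ref{lem:exact}, there is a first power of two $B'\geq B$ with $\delta_{2B'}(\fh)>\varepsilon_j$. It satisfies $\delta_{B'}(\fh)\leq\varepsilon_j$ and $B'\ll\log p$. So $B'$ is in the range \eqref{eq:range}, and $\Lambda\in\CE_j'(B')$. After summing a geometric series, it suffices to prove that $\BP_p(\CE_j'(B))\ll B^{-\alpha_j}$. By Lemma \ref{lem:red} and the induction hypothesis, it suffices to prove this bound for
\[
\CE:=\CE_j'(B)\setminus\Big(\CE_{\mathrm{red}}(B)\cup\bigcup_{i<j}\CE_i(B)\Big).
\]

For each $\Lambda\in\CE$, fix an algebra $\fh_\Lambda$ as in the definition of $\CE_j'(B)$. Let $b$ be as in \eqref{eq:b}. We claim that
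\begin{equation}\label{eq:unique}
\Lambda\in\CE\ \text{ and }\ \Lambda*b\in\CE\quad\Longrightarrow\quad\fh_{\Lambda*b}=(\fh_\Lambda)^b.
\end{equation}

Put $\fh=\fh_\Lambda$, $\fh'=(\fh_{\Lambda*b})^{1/b}$ and $\fk=\fh\cap\fh'$. The number $b$ is a unit at all primes up to $2B$, and $a(b)$ commutes with $Y$. Hence $\delta_B(\fh')\leq\varepsilon_j$. By Lemma \ref{lem:cramer}, the algebras $\fh'$, $\fk$ and $\fk+\fc(\fk)$ have size $O(r\log B)$ with respect to $\Lambda$. For $B\geq B_0$ this is at most $B^{2\alpha_j}$. By the same lemma,
\[
\delta_B(\fk)\leq2\varepsilon_j+O(rB^{-1}\log^2B)\leq\tfrac52\varepsilon_j.
\]
Since $\Lambda\notin\CE_{\mathrm{red}}(B)$, the algebra $\fk$ is irreducible. By Lemma \ref{lem:special}(b), $\fc(\fk)$ is commutative and $\fk+\fc(\fk)$ is special. For $i<j$ we have $2\alpha_j\leq\alpha_i$ and $\frac52\varepsilon_j\leq\varepsilon_i$, and $\Lambda\notin\CE_i(B)$. It follows that $\dim[\fk,\fk]\geq j$. Hence $\fk$, $\fh$ and $\fh'$ have the same derived algebra $\fs$.

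We have $\fh=\fs\oplus\fc(\fh)$ and $\fc(\fh)\subset\fc(\fk)$. The commutative algebra $\fc(\fk)$ commutes with both $\fs$ and $\fc(\fh)$, so $\fc(\fk)=\fc(\fh)$. In the same way $\fc(\fk)=\fc(\fh')$. Thus $\fh=\fh'$, which proves \eqref{eq:unique}.

By \eqref{eq:unique} and Lemma \ref{lem:drift}, for every $\Lambda\in\CE$ the probability that $\Lambda*b\in\CE$ is $O(1/r)$. Write $b=b_1/b_2$, where $b_1$ and $b_2$ are the independent, identically distributed products in \eqref{eq:b}. By (H1) and the Cauchy--Schwarz inequality,
\begin{align*}
\BP_p(\CE)^2&\leq\BE_\Lambda\big(\BE_{b_1}1_\CE(\Lambda*b_1)\big)^2\\
&=\BE_\Lambda\BE_b\,1_\CE(\Lambda)1_\CE(\Lambda*b)\ll\frac{\BP_p(\CE)}r.
\end{align*}
Hence $\BP_p(\CE)\ll B^{-\alpha_j}$, which completes the induction.
\end{proof}

\begin{rmk}
Intermediate subgroups are a real obstruction, and (H1) and (H2) alone do not imply equidistribution. Let $d=2k\geq4$ and $e_i=i$. Let $\BP_p$ be the uniform measure on the Lagrangian subspaces for the standard antidiagonal symplectic form. Then (H1) and (H2) hold, but every $[\Lambda]$ is a symplectic lattice.
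\end{rmk}

\section{Proof of the Equidistribution Theorem}

We now prove Theorem \ref{thm:adm}, and with it Theorems \ref{thm:main} and \ref{thm:mds}.

\begin{proof}[Proof of Theorem \ref{thm:adm}]
By Lemma \ref{lem:inv}, we may pass to a subsequence along which $\mu_p$ converges to an $a(\BQ^\times)$-invariant probability measure $\mu$. It suffices to verify the two hypotheses of Proposition \ref{prop:rigid}. We represent points of $X$ by $g\in G(\BR)\times K$, and we normalize $g_\infty$ to have determinant $\pm1$.

For a given rational subspace $\ff$, the matrices $g_\infty$ with $g_\infty\ft g_\infty^{-1}=\ff\otimes\BR$ differ from each other, on the right, by monomial matrices of determinant $\pm1$. Such matrices preserve $|x_1\cdots x_d|$. So there is a countable set $\Sigma\subset\BR$ such that, whenever (i) fails, every $x\in\BZ^dg_\infty$ satisfies $|x_1\cdots x_d|\in\Sigma$. This condition defines a null subset of $\BR^d$. By Lemma \ref{lem:first}, (i) holds almost everywhere.

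Suppose that (ii) fails on a set of positive measure. There are only countably many rational subalgebras. So there are a proper subalgebra $\fh_0$ containing the scalars, and numbers $T,\delta>0$, such that for every $B$ the open set
\[
O_B=\left\{G(\BQ)g:\
\begin{aligned}
&g\in G(\BR)\times K,\quad \|g_\infty\|<T,\\
&g_qYg_q^{-1}\bmod q\in(\fh_0)_q\ \text{ for all } B<q\leq2B
\end{aligned}\right\}
\]
satisfies $\mu(O_B)\geq\delta$.

Fix a large power of two $B$, and let $p\to\infty$. If $x_\Lambda$ meets $O_B$, then $\Lambda$ has a basis matrix $\beta$ with $\|p^{-k/d}\beta\|<T$, for which $\fh=\beta^{-1}\fh_0\beta$ satisfies $\delta_B(\fh)=0$. The size of $(\Lambda,\fh)$ is bounded in terms of $T$ and $\fh_0$ alone. If $\fh_0$ is reducible, then $\Lambda\in\CE_{\mathrm{red}}(B)$. Otherwise $\fh+\fc(\fh)$ is special by Lemma \ref{lem:special}(b), and $\Lambda\in\CE_j(B)$ for some $j$. By Theorem \ref{thm:avoid},
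\[
\delta\leq\mu(O_B)\leq\liminf_p\mu_p(O_B)\ll B^{-\alpha_{d^2}}.
\]
This is false for large $B$. Hence (ii) holds almost everywhere, and the proof is complete.
\end{proof}

\section{Applications of Theorem \ref{thm:main}}

The uniformity in $c$ allows us to pass from curves to torus orbits of any dimension.

\begin{cor}\label{cor:toric}
Let $\chi_1,\dots,\chi_d$ be distinct Laurent monomials in $n$ variables. As $t$ runs over $(\BF_p^\times)^n$ and $p\to\infty$, the lattices defined by $\sum_ic_i\chi_i(t)x_i\equiv0\pmod p$ equidistribute in $\CL$, uniformly in $c\in(\BF_p^\times)^d$.
\end{cor}

\begin{proof}
Choose a cocharacter $\lambda$ for which the characters $\chi_i\circ\lambda$ are distinct. Replace $t$ by $t\lambda(t')$, average over $t'\in\BF_p^\times$, and apply Theorem \ref{thm:main} with the coefficients $c_i\chi_i(t)$.
\end{proof}

For example, for $n\geq2$ this applies to the congruences $x_0+t_1x_1+\cdots+t_nx_n\equiv0$, where $t$ runs over the hyper-Kloosterman variety $t_1\cdots t_n=1$.

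Next we obtain the limit law of the lacunary spectral test. Let $\lambda_1$ denote the length of a shortest non-zero vector, let $\gamma_d=\max_\CL\lambda_1^2$ be Hermite's constant, and write $\Lambda_t$ for $\Lambda_{c,t}$ with $c=(1,\dots,1)$.

\begin{cor}
For every $y>0$, we have
\[
\lim_{p\to\infty}\frac{\#\{t\in\BF_p^\times:\ \lambda_1(\Lambda_t)\leq yp^{1/d}\}}{p-1}=m_\CL(\lambda_1\leq y).
\]
Moreover, $p^{-1/d}\max_t\lambda_1(\Lambda_t)\to\gamma_d^{1/2}$.
\end{cor}

\begin{proof}
The function $\lambda_1$ is continuous on $\CL$, its level sets are null, and $m_\CL$ has full support.
\end{proof}

Finally, we count the roots of sparse polynomials with very small coefficients. The family below has only about $p$ members, and each has one root on average.

\begin{cor}
Let $E\subset\BR^d$ be a bounded set of positive volume whose boundary is null. As $p\to\infty$,
\[
\sum_{0\neq x\in\BZ^d\cap p^{1/d}E}\#\Big\{t\in\BF_p^\times:\ \sum_{i=1}^dx_it^{e_i}=0\Big\}\sim p\vol(E).
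\]
\end{cor}

\begin{proof}
For $L\in\CL$, let $N_E(L)$ be the number of non-zero vectors of $L$ in $E$, and let $N_\epsilon(L)$ be the number of those of length at most $\epsilon$. The sum equals $\sum_tN_E([\Lambda_t])$. The function $N_E$ is locally bounded and continuous almost everywhere, and its integral is $\vol(E)$ by Siegel's mean value theorem \cite{Si45}. By Theorem \ref{thm:main}, it remains to bound the contribution of the lattices with $\lambda_1<\epsilon$, where $0<\epsilon<1$.

If $L\cap E$ spans $\BR^d$, then $N_E(L)\ll_E1$, because $L$ is unimodular. Otherwise $L\cap E$ is covered by $O_E(\epsilon^{1-d})$ balls of radius $\epsilon/2$, and each of them contains at most $1+N_\epsilon(L)$ points of $L$. So $N_E(L)\ll_E\epsilon^{1-d}N_\epsilon(L)$ whenever $\lambda_1(L)<\epsilon$. By (H2), the average of $N_\epsilon([\Lambda_t])$ is $O(\epsilon^d)$. Hence these lattices contribute $O_E(\epsilon p)$, and we let $\epsilon\to0$.
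\end{proof}

\begin{thebibliography}{ELMV11}

\bibitem[BM23]{BM23} V. Blomer and Ph. Michel, \emph{The unipotent mixing conjecture}, J. Anal. Math. 151 (2023).

\bibitem[BL03]{BL03} J. Bourgain and E. Lindenstrauss, \emph{Entropy of quantum limits}, Comm. Math. Phys. 233 (2003).

\bibitem[COU01]{COU01} L. Clozel, H. Oh and E. Ullmo, \emph{Hecke operators and equidistribution of Hecke points}, Invent. Math. 144 (2001).

\bibitem[CM67]{CM67} R. R. Coveyou and R. D. MacPherson, \emph{Fourier analysis of uniform random number generators}, J. ACM 14 (1967).

\bibitem[DM93]{DM93} S. G. Dani and G. A. Margulis, \emph{Limit distributions of orbits of unipotent flows and values of quadratic forms}, Adv. Soviet Math. 16 (1993).

\bibitem[EK05]{EK05} M. Einsiedler and A. Katok, \emph{Rigidity of measures: the high entropy case and non-commuting foliations}, Israel J. Math. 148 (2005).

\bibitem[EL10]{EL10} M. Einsiedler and E. Lindenstrauss, \emph{Diagonal actions on locally homogeneous spaces}, in: Homogeneous flows, moduli spaces and arithmetic, Clay Math. Proc. 10 (2010).

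\bibitem[EL23]{EL23} M. Einsiedler and E. Lindenstrauss, \emph{Rigidity of non-maximal torus actions, unipotent quantitative recurrence, and Diophantine approximations}, arXiv:2307.04163.

\bibitem[ELMV11]{ELMV11} M. Einsiedler, E. Lindenstrauss, Ph. Michel and A. Venkatesh, \emph{Distribution of periodic torus orbits and Duke's theorem for cubic fields}, Ann. of Math. 173 (2011).

\bibitem[ELS21]{ELS21} M. Einsiedler, M. Luethi and N. Shah, \emph{Primitive rational points on expanding horocycles in products of the modular surface with the torus}, arXiv:1901.03078.

\bibitem[EMSS16]{EMSS16} M. Einsiedler, S. Mozes, N. Shah and U. Shapira, \emph{Equidistribution of primitive rational points on expanding horospheres}, Compos. Math. 152 (2016).

\bibitem[GM03]{GM03} D. Goldstein and A. Mayer, \emph{On the equidistribution of Hecke points}, Forum Math. 15 (2003).

\bibitem[GQS67]{GQS67} V. Guillemin, D. Quillen and S. Sternberg, \emph{The classification of the irreducible complex algebras of infinite type}, J. Analyse Math. 18 (1967).

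\bibitem[Kh19]{Kh19} I. Khayutin, \emph{Joint equidistribution of CM points}, Ann. of Math. 189 (2019).

\bibitem[KM98]{KM98} D. Kleinbock and G. A. Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. 148 (1998).

\bibitem[LC97]{LC97} P. L'Ecuyer and R. Couture, \emph{An implementation of the lattice and spectral tests for multiple recursive linear random number generators}, INFORMS J. Comput. 9 (1997).

\bibitem[MT94]{MT94} G. A. Margulis and G. M. Tomanov, \emph{Invariant measures for actions of unipotent groups over local fields on homogeneous spaces}, Invent. Math. 116 (1994).

\bibitem[Pa69]{Pa69} W. Parry, \emph{Entropy and generators in ergodic theory}, Benjamin, 1969.

\bibitem[Ra95]{Ra95} M. Ratner, \emph{Raghunathan's conjectures for Cartesian products of real and $p$-adic Lie groups}, Duke Math. J. 77 (1995).

\bibitem[Ro47]{Ro47} C. A. Rogers, \emph{Existence theorems in the geometry of numbers}, Ann. of Math. 48 (1947).

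\bibitem[RS61]{RS61} V. A. Rokhlin and Ya. G. Sinai, \emph{Construction and properties of invariant measurable partitions}, Dokl. Akad. Nauk SSSR 141 (1961).

\bibitem[Si45]{Si45} C. L. Siegel, \emph{A mean value theorem in geometry of numbers}, Ann. of Math. 46 (1945).

\bibitem[SV05]{SV05} A. Str\"ombergsson and A. Venkatesh, \emph{Small solutions to linear congruences and Hecke equidistribution}, Acta Arith. 118 (2005).

\bibitem[To00]{To00} G. Tomanov, \emph{Orbits on homogeneous spaces of arithmetic origin and approximations}, Adv. Stud. Pure Math. 26 (2000).

\bibitem[Zi84]{Zi84} R. J. Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
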